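\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\dd}{\mathrm d}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Wa}{W^{\mathrm a}}
\newcommand{\PD}{\mathrm{PD}(1)}
\newcommand{\nf}[1]{\|#1\|_{(4)}}
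\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Eigenvalue monodromy in the complex Ginibre dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let an $N\times N$ matrix perform a Brownian motion with complex Ginibre increments. Its eigenvalues never meet, but the overlaps of the eigenvectors drive them around one another, so that their final order is a random permutation of their initial order. We prove that the cycle lengths of this permutation, divided by $N$, converge to the Poisson--Dirichlet law with parameter one. The initial matrices, which need not be normal, may be any bounded sequence converging in $*$-moments. The rule for ordering the eigenvalues is arbitrary, and the time may be any fixed time at which the bulk of the limiting spectrum is connected. In particular, the result holds at every positive time for Dyson's Brownian motion of the Ginibre ensemble, although the permutation is not asymptotically uniform. It also gives a universal law for the eigenvalue monodromy of loops of matrices which contain such a Brownian piece.
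\end{abstract}

\section{Introduction}

For $N\in\mathbb N$, let $B(t)$ be an $N\times N$ matrix whose entries are independent complex Brownian motions with $\E|B_{jk}(t)|^2=t/N$. Thus $B(1)$ is a complex Ginibre matrix. Given a deterministic matrix $A=A_N$ with $N$ distinct eigenvalues, set
\[
M(t)=A+B(t)\,.
\]
The discriminant of $M(t)$ is a conformal local martingale started away from zero, so almost surely it never vanishes. The eigenvalues $\la_1(t),\dots,\la_N(t)$ can therefore be followed continuously, and $M(t)=\sum_i\la_i(t)Q_i(t)$, where $Q_i$ is the rank one projection built from the $i$-th right and left eigenvectors. The eigenvalues are conformal martingales, with
\begin{equation}\label{eq:SDE}
\dd\la_i=\Tr(Q_i\,\dd B)\,,\qquad \dd\langle\la_i,\overline{\la_j}\rangle=N^{-1}\Tr(Q_iQ_j^\dag)\,\dd t\,,
\end{equation}
see \cite{BD,GW}. Their covariances are exactly the eigenvector correlations introduced by Chalker and Mehlig \cite{CM} and extended to all orders by Crawford and Rosenthal \cite{CR}.

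In Dyson's Hermitian dynamics the eigenvalues are confined to a line and keep their order forever. In the plane they can pass around each other. Moreover, $\Tr(Q_iQ_i^\dag)$ is typically of order $N$, so each eigenvalue travels a macroscopic distance in unit time, while the spectrum as a whole remains essentially deterministic. Most of this motion is thus a rearrangement of the eigenvalues, which no symmetric function of them can detect.

In this paper we ask what the rearrangement looks like. List the eigenvalues at time $0$ and at time $T$, say by increasing real part. The trajectories then define a permutation $\si$ of $[N]=\{1,\dots,N\}$. Does it have cycles of length comparable to $N$? What is the law of their lengths, and how does it depend on $A$ and on $T$?

We show that the answer is universal. Whenever the bulk of the limiting spectrum at time $T$ is connected, the macroscopic cycle lengths of $\si$ have the same limit as those of a uniform permutation. For example, the probability that a single cycle contains more than half of the eigenvalues tends to $\log 2$.

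\subsection{Motivation}

As recalled in \cite{CR}, eigenvector correlations entered the subject through a dynamical question: how do the eigenvalues move along the loop $\cos(\theta)M+\sin(\theta)M'$ through two independent Ginibre matrices? Much is now known about the correlations at a fixed time. The law of $\Tr(Q_iQ_i^\dag)$ was found by Bourgade and Dubach \cite{BD} and by Fyodorov \cite{F}, and Osman \cite{O} proved its universality. The dynamics is harder, because \eqref{eq:SDE} is not a closed equation. Burda et al.\ \cite{BGNTW} related the mean overlap to the evolution of the density, mean square displacements were computed in \cite{BD}, and Bourgade, Cipolloni and Huang \cite{BCH} determined the space-time fluctuations of linear statistics. None of these results describes the permutation.

For a closed loop of matrices, the permutation is the \emph{monodromy} of the eigenvalues. It is caused by the exceptional points enclosed by the loop, at which two eigenvalues and their eigenvectors coalesce. Its cycles are the components of the link traced out by the spectrum, and for small systems such braids have been measured in experiments \cite{Patil}. Shapiro and Zarembo \cite{SZ} studied the exceptional points of random pencils, and their limiting distribution is the subject of \cite{Sh}. The monodromy itself has been investigated for very small matrices \cite{GSZ} and by simulation \cite{V}. We know of no earlier limit theorem for the cycles of the eigenvalue monodromy along a path of large non-Hermitian random matrices.

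One may also regard the trajectories as the world lines of a gas of identical particles. The long cycles formed by such world lines are expected to follow a Poisson--Dirichlet law, because local reconnections should act on them as an effective split-merge process \cite{GLU}. Schramm \cite{Sch} proved the law for random transpositions, and Ioffe and T\'oth \cite{IT} derived the split-merge process for stationary random stirring. We borrow this mechanism, together with the uniqueness theorem of Diaconis, Mayer-Wolf, Zeitouni and Zerner \cite{DMZZ}. In our setting no transpositions are given in advance. They have to be extracted from the matrix dynamics, and their rates depend on heavy-tailed overlaps.

\subsection{Basic notions and the main result}

We say that $A_N$ converges in $*$-moments to an element $a$ of a tracial von Neumann algebra with trace $\tau$ if $N^{-1}\Tr P(A_N,A_N^\dag)\to\tau(P(a,a^*))$ for every noncommutative polynomial $P$. Every norm-bounded sequence has such a limit along a subsequence. The bulk of the limiting spectrum of $M(t)$ is then the open set
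\[
\Omega_t=\big\{z\in\C~:~\tau(|a-z|^{-2})>1/t\big\}\,,
\]
where the trace may be infinite; see Section \ref{sec:mean}.

An \emph{ordering} is any measurable rule, possibly depending on $A_N$, which lists the eigenvalues of $M(T)$ as $z_1,\dots,z_N$. It defines a permutation $\si$ by
\[
\la_i(T)=z_{\si(i)}\,,\qquad \forall i\in[N]\,.
\]
Let $\CP$ be the set of sequences $p_1\ge p_2\ge\dots\ge0$ with sum $1$, equipped with the $\ell^1$ metric. Let $\ell(\si)\in\CP$ list the cycle lengths of $\si$, divided by $N$. The law $\PD$ on $\CP$ is that of the decreasing rearrangement of $u_1,(1-u_1)u_2,(1-u_1)(1-u_2)u_3,\dots$, where the $u_k$ are independent and uniform on $[0,1]$.

\begin{theorem}\label{T:1}
Assume that $\sup_N\|A_N\|<\infty$ and that $A_N$ converges in $*$-moments to $a$. Fix $T>0$ such that $\Omega_T$ is connected. Then, for every choice of orderings, $\ell(\si)$ converges in law to $\PD$. The convergence also holds conditionally on the final matrix: for every bounded continuous $G:\CP\to\R$,
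\[
\E\big[G(\ell(\si))\,\big|\,M(T)\big]\longrightarrow\int G\,\dd\PD\qquad\text{in probability.}
\]
\end{theorem}

\begin{remark*}
The set $\Omega_T$ is connected as soon as one of its components contains the spectrum of $a$. Indeed, $\tau(|a-z|^{-2})$ is subharmonic off the spectrum and vanishes at infinity, so the maximum principle excludes any other component. This applies, for every $T>0$, to circular, semicircular and Haar unitary $a$, and to the limits of banded Toeplitz matrices. Some assumption is needed: if $A$ is diagonal with two very distant clusters of eigenvalues, then no eigenvalue passes from one to the other.
\end{remark*}

\begin{corollary}\label{C:1}
The sequence $\ell(\si)$ converges in law to $\PD$ in each of the following cases.
\begin{enumerate}
\item[(1)] The process $M$ is replaced by the stationary Ornstein--Uhlenbeck process on Ginibre matrices, and $T>0$ is arbitrary.
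\item[(2)] The matrices $A_N$ are not assumed to converge, and $T>4\sup_N\|A_N\|^2$.
\item[(3)] The assumptions of Theorem \ref{T:1} hold, $\Gamma_N$ is any loop of matrices with simple spectrum based at $A_N$, and $\si$ is the monodromy of the loop which follows $M$ up to time $T$, returns to $A_N$ along a segment, and then follows $\Gamma_N$.
\end{enumerate}
\end{corollary}

These results are not a consequence of mixing. In case (1), the sum $\sum_i\overline{\la_i(0)}z_{\si(i)}$ has mean asymptotic to $e^{-T/2}N/2$, whereas it would be $o(N)$ for an independent uniform permutation. Case (3) applies to the Chalker--Mehlig loop with a Brownian detour of any fixed duration, however short. The smooth loop with no detour is not covered, and remains open.

The proof has four parts. In Section \ref{sec:2} we show that when two eigenvalues come extremely close, a tiny piece of the path decides on which side they pass. Resampling this piece gives an exact symmetry, which multiplies $\si$ by a transposition. In Section \ref{sec:3} we express the number of such encounters of each pair as a stochastic integral, and deduce a compactness bound for the matrix of these numbers. In Section \ref{sec:4} we use the eigenvector overlaps and a parabolic equation to show that this matrix connects every macroscopic set of labels to its complement. Finally, in Section \ref{sec:5} we prove that these properties force the transposition to act on the cycle lengths as a uniform one would. No local law or exact formula for the overlaps is needed.

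\section{Rewriting the permutation}\label{sec:2}

Throughout, $N$ is large and $C,c$ are positive constants independent of $N$. We write $|X|$ for the Hilbert--Schmidt norm, in which all distances between matrices are measured, and $\|X\|$ for the operator norm. The symbols $o_\BP(1)$ and $O_\BP(1)$ denote sequences which tend to zero in probability and tight sequences. Set $t_0=T/2$; we shall only use the randomness of the path after time $t_0$. By Doob's inequality and the standard bounds on the norm of a Gaussian matrix, $\sup_{t\le T}\|M(t)\|$ has moments bounded uniformly in $N$, and it is less than a constant $K\ge1$ with probability tending to one.

\subsection{Regular matrices}

Let $\CZ$ be the set of matrices with a repeated eigenvalue. Let $\CZ'\subset\CZ$ consist of those which have at most $N-2$ distinct eigenvalues, or an eigenspace of dimension at least two. Set
\[
\eta=N^{-10}\,,\qquad \eps=\eta^{20}\,.
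\]
We call $X$ \emph{regular} if $\|X\|\le K$ and $\dist(X,\CZ')\ge\eta$. We call it \emph{spread} if, for every $\delta>0$, each disc of radius $\delta$ contains at most $C_1(\delta N+\log^3N)$ eigenvalues, where $C_1$ is a large constant. Let $\gap(X)$ be the least distance between two eigenvalues. For a function $f$ on $\C$ and $X\notin\CZ$, write $f(X)=\sum_if(\la_i)Q_i$.

\begin{lemma}\label{L:det}
Let $X\notin\CZ$ be regular.
\begin{enumerate}
\item[(1)] At most one pair of eigenvalues of $X$ is within distance $N\eps$.
\item[(2)] We have $|f(X)|\le N^C\|f\|_{C^1}$. If $z$ is at distance at least $N^{-2}$ from the spectrum, then $\|(X-z)^{-1}\|\le N^C$.
\item[(3)] Suppose that $\gap(X)=\eps$. On the ball of radius $\eta^7$ around $X$, the sum and the squared difference $D$ of the two closest eigenvalues extend holomorphically, and the other eigenvalues are simple and holomorphic. Moreover, $\eta\le|\nabla D(X)|\le N^C$, and
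\[
\big|D(X+E)-D(X)-\dd D(X)[E]\big|\le C\eta^{-12}|E|^2\qquad\text{for }|E|\le\eta^7\,.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:prob}
With probability tending to one, $M(t)$ is regular and spread for all $t\in[t_0,T]$, and $\gap(M(t))>N\eps$ for $t\in\{t_0,T\}$.
\end{lemma}

The proofs are given in Appendix \ref{app}.

\subsection{Collisions}

Let $\alpha_1$ be the first time $t\ge t_0$ at which $\gap(M(t))\le\eps$. Suppose that $\alpha_k\le T$ and that $M(\alpha_k)$ is regular with gap equal to $\eps$. We then say that the $k$-th \emph{collision} occupies the interval $[\alpha_k,\alpha_k+h_k]$, where
\[
h_k=\frac{N\eps^4}{|\nabla D(M(\alpha_k))|^2}\,.
\]
From time $\alpha_k+h_k$ we wait until the gap is at least $N\eps$, and we let $\alpha_{k+1}$ be the next time at which it equals $\eps$. The construction stops at the first $k$ for which the conditions on $\alpha_k$ fail. Since $h_k\ge N^{-C}$, there are at most $N^C$ collisions. The \emph{labels} of a collision are the indices of the two closest eigenvalues at time $\alpha_k$.

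Let $\omega_k$ be the bridge of $M$ during the $k$-th collision, that is, $M$ minus its linear interpolation, Brownian rescaled to unit time. The times $\alpha_k,h_k$ are determined by the \emph{skeleton}, by which we mean the path outside the open collision intervals. By the strong Markov property, replacing $\omega_1,\omega_2,\dots$ successively by independent standard bridges changes neither the skeleton nor the law of $M$. We may thus take the $\omega_k$ to be i.i.d.\ and independent of the skeleton.

Let $(\omega_k')$ be an independent copy of $(\omega_k)$. The bridges $\omega_k$ and $\omega_k'$ give two paths from $M(\alpha_k)$ to $M(\alpha_k+h_k)$, and hence a loop. Call the collision \emph{active} if the monodromy of this loop is the transposition of the two closest eigenvalues. This condition is symmetric in $\omega_k,\omega_k'$ and does not involve the other bridges. Let $\CH_k$ be generated by the path up to time $\alpha_k$ and by $\omega_1',\dots,\omega_{k-1}'$.

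\begin{lemma}\label{L:coin}
There is a constant $c_0>0$ such that, given $\CH_k$ and provided that the $k$-th collision occurs, it is active with probability at least $c_0$. With conditional probability at least $1-e^{-cN}$, the gap is less than $N\eps$ throughout the collision.
\end{lemma}

\begin{proof}
Write $X=M(\alpha_k)$ and $E(s)=M(\alpha_k+sh_k)-X$ for $s\in[0,1]$. Since $|D(X)|=\eps^2$, the choice of $h_k$ makes $\beta(s)=\dd D(X)[E(s)]/D(X)$ a standard complex Brownian motion. Outside an event of probability $e^{-cN}$, all entries of $E(s)$ stay below $\sqrt{h_k}$ in modulus. Then $|E(s)|\le N\sqrt{h_k}\le N^{3/2}\eps^2/\eta$ and $|\beta(s)|\le N^{3/2}$. Lemma \ref{L:det}(3) gives, uniformly in $s$,
\[
D(X+E(s))=D(X)\big(1+\beta(s)+o(1)\big)\,.
\]
As the squared gap is at most $|D|$, the second assertion follows.

The same formula holds along the other path with a Brownian motion $\beta'$, and $\beta,\beta'$ are conditionally independent given their common endpoint. Their joint law depends neither on $X$ nor on $N$. With positive probability, the closed curve formed by $1+\beta$ and $1+\beta'$ winds once around the origin while staying at distance at least $1/2$ from it. On this event $D$ winds once around the origin, so $\sqrt D$ changes sign and the two closest eigenvalues are exchanged. The other eigenvalues are holomorphic on the ball and return to themselves.
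\end{proof}

Let $\CG$ be the event that the conclusions of Lemma \ref{L:prob} hold and that the gap is less than $N\eps$ throughout every collision. Then $\BP(\CG)\to1$. On $\CG$ all collisions end before time $T$. Furthermore, by Lemma \ref{L:det}(1), the collisions with labels $\{i,j\}$ are then in bijection with the upcrossings of $[\eps,N\eps]$ by $|\la_i-\la_j|$ during $[t_0,T]$.

\subsection{Switching a collision}

Counting only the collisions which end by time $T$, define
\[
W_{ij}=\log N\cdot\#\{\text{collisions with labels }\{i,j\}\}\,,
\]
and define $\Wa$ in the same way from the active ones. For a matrix $X$ and $S,S'\subset[N]$, write $X(S,S')=\sum_{i\in S,j\in S'}X_{ij}$.

\begin{claim}\label{clm:active}
With probability tending to one,
\[
\Wa(S,S^c)\ge\tfrac12c_0W(S,S^c)-N\log N\,,\qquad\forall S\subset[N]\,.
\]
\end{claim}

\begin{proof}
Fix $S$. Let $\chi_k$ indicate that the $k$-th collision occurs and has exactly one label in $S$, and let $\xi_k$ indicate that it is active. The variable $\chi_k$ is $\CH_k$-measurable, so Lemma \ref{L:coin} gives $\E[e^{-\chi_k\xi_k}|\CH_k]\le e^{-c_0\chi_k/2}$. Hence $\sum_k\chi_k(c_0/2-\xi_k)$ exceeds $N$ with probability at most $e^{-N}$. Take a union bound over the $2^N$ sets and intersect with $\CG$.
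\end{proof}

Choose uniformly one of the active collisions which end by time $T$, and let $(I,J)$ be its labels in a uniformly random order. If there is none, let $I=J$ be uniform in $[N]$. The \emph{switching} exchanges $\omega_k$ and $\omega_k'$ for the chosen collision, and does nothing if there is none. A tilde denotes a quantity computed after the switching.

\begin{proposition}\label{P:switch}
The switching preserves the probability measure and leaves $M(T)$ and $(I,J)$ unchanged. Moreover,
\[
\widetilde\si=\si\circ(I\,J)\,.
\]
The only entries of $\Wa$ which may change are $\Wa_{Il}$ and $\Wa_{Jl}$ for $l\notin\{I,J\}$, together with their transposes, and each sum $\Wa_{Il}+\Wa_{Jl}$ is preserved.
\end{proposition}

\begin{proof}
For each $k$, exchanging $\omega_k$ and $\omega_k'$ preserves the measure, the skeleton and the set of active collisions. It therefore also preserves the probability that $k$ is chosen. The trajectories before the chosen collision are unchanged, and after it those labeled $I$ and $J$ are exchanged. This gives the remaining assertions.
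\end{proof}

\section{Counting collisions via a martingale expansion}\label{sec:3}

For a real symmetric $N\times N$ matrix $X$, define the norm $\nf{X}=N^{-1}(\Tr X^4)^{1/4}$. It satisfies
\begin{equation}\label{eq:norms}
N^{-2}|X(S,S')|\le\nf X\le N^{-1}|X|\,.
\end{equation}
Put $q_i=N^{-1/2}Q_i$, and for $\delta\in(0,1]$ let
\[
V^\delta_{ij}=\frac1{2\delta^2}\int_{t_0}^T\ind_{\{|\la_i-\la_j|<\delta\}}\,|q_i-q_j|^2\,\dd t\,.
\]
Although $W$ counts events at the scale $N^{-200}$, it is close to this macroscopic quantity.

\begin{proposition}\label{P:compact}
We have $\nf W=O_\BP(1)$. Furthermore, for every $\gamma>0$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\BP\big(\nf{W-V^\delta}>\gamma\big)=0\,.
\]
\end{proposition}

The proof rests on the following inequality, in the spirit of the noncommutative Burkholder--Gundy inequalities \cite{PX}. It assumes nothing about the correlations between the entries.

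\begin{lemma}\label{L:four}
Let $X=\sum_r\int G_r\,\dd\beta_r$, where the $\beta_r$ are finitely many independent real Brownian motions and the $G_r$ are predictable real symmetric $N\times N$ matrices with at most $n$ nonzero entries in each row. Then, at any time,
\[
\E\nf X^4\le C\,\frac nN\,\max_{i,j}\E\big[\langle X_{ij}\rangle^2\big]\,.
\]
\end{lemma}

\begin{proof}
By It\^o's formula, the drift of $\Tr X^4$ is
\[
\sum_r\big(4\Tr(X^2G_r^2)+2\Tr(XG_rXG_r)\big)\le6\sum_r\Tr(X^2G_r^2)\,.
\]
By the Cauchy--Schwarz inequality, $|G_rx|^2\le n\sum_{i,j}(G_r)_{ij}^2x_i^2$ for every vector $x$. Thus $G_r^2$ is bounded by the diagonal matrix with entries $n\sum_j(G_r)_{ij}^2$. After localization we obtain
\[
\E\Tr X^4\le6n\sum_{i,j,k}\E\int X_{ik}^2\,\dd\langle X_{ij}\rangle\le6n\sum_{i,j,k}\E\big[\langle X_{ij}\rangle\sup X_{ik}^2\big]\,.
\]
The Cauchy--Schwarz and Burkholder--Davis--Gundy inequalities complete the proof.
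\end{proof}

\subsection{Proof of Proposition \ref{P:compact}}

Fix $\delta\in(0,1]$ and $i\ne j$. By \eqref{eq:SDE}, $Y=Y_{ij}=\log|\la_i-\la_j|$ is a local martingale with $\dd\langle Y\rangle=\frac12e^{-2Y}|q_i-q_j|^2\dd t$. On $[t_0,T]$, let $H=H_{ij}$ equal $0$ from any time at which $|\la_i-\la_j|\le\eps$ until this distance next reaches $N\eps$, and let it equal $1$ otherwise. During each upcrossing $Y$ increases by exactly $\log N$. Hence, on $\CG$,
\[
W_{ij}=Y(T)-Y(t_0)-\int_{t_0}^TH\,\dd Y\,.
\]
Let $\psi$ be the function with $\psi'(y)=\min\{1,e^{2y}/\delta^2\}$ and $\psi(y)=y$ for $y\ge\log\delta$. Then $V_{ij}^\delta=\frac12\int\psi''(Y)\dd\langle Y\rangle$. Subtracting It\^o's formula for $\psi(Y)$, we get on $\CG$
\begin{equation}\label{eq:Tanaka}
W_{ij}-V^\delta_{ij}=\big[Y-\psi(Y)\big]_{t_0}^T-\int_{t_0}^T\big(H-\psi'(Y)\big)\,\dd Y\,.
\end{equation}

We split both terms according to the bands $\{-l-1\le Y<-l\}$. Only the integers $l\ge l_\delta:=\lfloor\log(1/\delta)\rfloor$ contribute. When $M(t)$ is spread, each $i$ has at most
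\[
n_l=C_1(e^{-l}N+\log^3N)
\]
partners $j$ in band $l$. On this band $|Y-\psi(Y)|\le C(l+1)$. On $\CG$, the bands with $l>\log(1/\eps)$ are empty at times $t_0$ and $T$. By \eqref{eq:norms}, the square of the norm $\nf{\cdot}$ of the first term in \eqref{eq:Tanaka} is then at most
\begin{equation}\label{eq:bdry}
C\sum_{l\ge l_\delta}(l+1)^2e^{-l}+CN^{-1}\log^6N\,.
\end{equation}

Let $\zeta$ be the minimum of $T$ and the first time after $t_0$ at which $\|M(t)\|>K$ or $M(t)$ is not spread. On $\CG$, the integral in \eqref{eq:Tanaka} equals $\sum_{l\ge l_\delta}X^l_{ij}$, where
\[
X^l_{ij}=\int_{t_0}^\zeta\ind_{\{-l-1\le Y<-l\}}\big(H-\psi'(Y)\big)\,\dd Y\,.
\]
Since $H=0$ when $Y\le\log\eps$, the integrand is bounded by $b_l=\min\{1,e^{-2l}/\eps^2\}$. Before time $\zeta$ we have $Y\le\log(2K)$. It\^o's formula for $(Y+l+1)_+^2$ therefore shows that, given the past at any time, the remaining part of $\int^\zeta\ind_{\{Y\ge-l-1\}}\dd\langle Y\rangle$ has mean at most $C(l+1)^2$. Writing its square as a double integral, we find that its second moment is at most $C(l+1)^4$. Thus $\E\langle X^l_{ij}\rangle^2\le Cb_l^4(l+1)^4$, and Lemma \ref{L:four} yields
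\begin{equation}\label{eq:mart}
\sum_{l\ge l_\delta}\E\nf{X^l}\le C\sum_{l\ge l_\delta}b_l(l+1)\Big(\frac{n_l}N\Big)^{1/4}\le C\sum_{l\ge l_\delta}(l+1)e^{-l/4}+CN^{-1/4}\log^3N\,.
\end{equation}
The second assertion follows from \eqref{eq:bdry} and \eqref{eq:mart}.

With $\delta=1$, the same bounds give $\nf{W-V^1}=O_\BP(1)$. Finally, $V^1_{ij}\le\int_{t_0}^T(|q_i|^2+|q_j|^2)\dd t$. These are the quadratic variations of martingales bounded by $\sup_t\|M(t)\|$, so their second moments are bounded. Hence $\nf{V^1}=O_\BP(1)$ by \eqref{eq:norms}. \qed

\section{Averaging over the eigenvectors}\label{sec:4}

Our next goal is to show that a macroscopic set of eigenvalues cannot avoid its complement, even if the set is chosen with knowledge of the entire path.

\begin{proposition}\label{P:connected}
For every $\gamma\in(0,1/2)$,
\[
\lim_{c\downarrow0}\limsup_{N\to\infty}\BP\Big(\min_{\gamma N\le|S|\le(1-\gamma)N}\Wa(S,S^c)\le cN^2\Big)=0\,.
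\]
\end{proposition}

\subsection{The limiting density and the mean overlap}\label{sec:mean}

We use the following known facts. By \'Sniady \cite[Theorem 6]{Sn}, for every $t>0$ the empirical eigenvalue distribution of $M(t)$ converges in probability to the Brown measure of $a+\sqrt t\,x$, where $x$ is circular and $*$-free from $a$. By Zhong \cite{Z} and Belinschi, Yin and Zhong \cite[Theorem 7.10]{BYZ}, this measure has a density $\rho(t,z)\le1/(\pi t)$ which is positive on $\Omega_t$, and its potential is
\[
U(t,z):=\int\log|z-z'|^2\rho(t,z')\,\dd^2z'=\max_{w\ge0}\Big\{\tau\big(\log(|a-z|^2+w)\big)-\frac wt\Big\}\,.
\]
The maximizer $w(t,z)\le t$ vanishes off $\Omega_t$, and on $\Omega_t$ it is the positive solution of $\tau((|a-z|^2+w)^{-1})=1/t$. Define
\[
m(t,z)=\frac1\pi\partial_tU(t,z)=\frac{w(t,z)}{\pi t^2}\,,\qquad \CD=\{(t,z)~:~t_0<t<T,\ z\in\Omega_t\}\,.
\]
The set $\CD$ is open. By the implicit function theorem, $m$ and $\rho=\pi^{-1}\partial\bar\partial U$ are smooth on $\CD$. They are bounded and positive there, and $m$ vanishes outside $\CD$.

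The density $\rho$ also vanishes almost everywhere outside $\CD$. Indeed, for $s<t$ the function $U(t,\cdot)-U(s,\cdot)$ has bounded Laplacian and vanishes off $\Omega_t$, so its Laplacian vanishes almost everywhere off $\Omega_t$. The mass which $\rho(s,\cdot)$ gives to the closed set $\Omega_t^c$ is thus the same for all $s\le t$. Letting $s\downarrow0$, this mass is at most that given to $\Omega_t^c$ by the Brown measure of $a$. The latter is zero, because $\tau(|a-z|^{-2})=\infty$ almost everywhere for that measure \cite[Section 2]{EJ}.

On $[t_0,T]\times\C$, introduce for $S\subset[N]$ the measures
\[
\mu_S=\frac1N\sum_{i\in S}\delta_{\la_i(t)}(\dd z)\,\dd t\,,\qquad\nu_S=\frac1N\sum_{i\in S}|q_i(t)|^2\delta_{\la_i(t)}(\dd z)\,\dd t\,,
\]
omitting the subscript when $S=[N]$. As observed at the end of Section \ref{sec:3}, the total mass of $\nu$ is bounded in $L^2$. On $\CG$ these measures live on the compact set $\{|z|\le K\}$, so test functions may be cut off outside it. For a function $g(t,z)$ let
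\[
F_t(g)=\frac1N\sum_ig(t,\la_i(t))\,q_i(t)\,.
\]

\begin{lemma}\label{L:mean}
For every bounded continuous $g$, we have $\int_{t_0}^T|F_t(g)|^2\dd t=o_\BP(1)$. Moreover, $\mu$ and $\nu$ converge weakly, in probability, to the measures with densities $\rho$ and $m$.
\end{lemma}

For $a=0$ and $t=1$, the function $m$ is the Chalker--Mehlig density $(1-|z|^2)/\pi$. The link between the mean overlap and the time derivative of the potential goes back to \cite{BGNTW}.

\begin{proof}
Let $f\in C_c^\infty(\C)$ and $1<r<2$. The norm of a row of $(M(t)-z)^{-1}$ is the reciprocal of the distance from one column of $M(t)-z$ to the span of the others. Given the others, this distance is the modulus of a shifted complex Gaussian variable of variance $t/N$. Hence $\E|(M(t)-z)^{-1}|^r\le C_rN^{1+r/2}\le C_rN^2$. The Cauchy--Pompeiu formula
\[
f(M(t))=\frac1\pi\int\bar\partial f(z)\,(M(t)-z)^{-1}\,\dd^2z
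\]
then gives $\E|f(M(t))|^r\le C_{r,f}N^2$. On $\CG$, Lemma \ref{L:det}(2) gives $|f(M(t))|^2\le N^{C(2-r)}|f(M(t))|^r$, with $C$ independent of $r$. Since $F_t(f)=N^{-3/2}f(M(t))$, taking $r$ close to $2$ proves the first assertion for $f$. It extends to all $g$ by uniform approximation with sums of products $\chi(t)f(z)$, because $\int|F_t(g)|^2\dd t\le\nu(|g|^2)$.

The convergence of $\mu$ follows from \'Sniady's theorem. For real $f\in C_c^\infty(\C)$ let $\varphi=\pi^{-1}f*\log|\cdot|^2$, so that $\partial\bar\partial\varphi=f$. By It\^o's formula,
\[
\int_{[s,t]\times\C}f\,\dd\nu=\frac1N\sum_i\big(\varphi(\la_i(t))-\varphi(\la_i(s))\big)-\frac2N\re\sum_i\int_s^t\partial\varphi(\la_i)\,\dd\la_i\,.
\]
The last term has quadratic variation $2\int_s^t|F_u(\partial\varphi)|^2\dd u=o_\BP(1)$. The first converges to $\pi^{-1}\int f(z)(U(t,z)-U(s,z))\dd^2z$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{P:connected}}

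Suppose that the proposition fails. Along a subsequence, the minimum is then $o(N^2)$ on events whose probabilities are bounded below. Let $S$ be a minimizer on these events, and let $S=\emptyset$ elsewhere. By Claim \ref{clm:active},
\begin{equation}\label{eq:hyp}
N^{-2}W(S,S^c)=o_\BP(1)\,.
\end{equation}
Pass to a further subsequence along which $(\mu_S,\nu_S,|S|/N)$ converges in law. By Lemma \ref{L:mean}, the limits of $\mu_S$ and $\nu_S$ have densities $p\rho$ and $p'm$, where $p,p':\CD\to[0,1]$ are random. We shall reach a contradiction by showing that the limit of $|S|/N$ is almost surely $0$ or $1$.

The first claim says that $S$ and $S^c$ occupy disjoint regions of space-time.

\begin{claim}\label{clm:seg}
Almost surely, $p=p'\in\{0,1\}$ almost everywhere on $\CD$.
\end{claim}

\begin{proof}
Let $\phi\ge0$ be smooth, with integral one and support in $\{|z|<1/2\}$. Put $\phi_{\delta,z}(\la)=\delta^{-2}\phi((z-\la)/\delta)$, and define
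\[
k_\delta(\la-\la')=\int\phi_{\delta,z}(\la)\phi_{\delta,z}(\la')\,\dd^2z\le C\delta^{-2}\ind_{\{|\la-\la'|<\delta\}}\,.
\]
Split $F_t(\phi_{\delta,z})=F+F'$ into the sums over $S$ and over $S^c$. Expanding $|q_i-q_j|^2$ and using $2\re\Tr(FF'^\dag)\le\frac12|F+F'|^2$, we obtain
\begin{align*}
\Xi_\delta&:=\frac1{N^2}\sum_{i\in S,\,j\notin S}\int_{t_0}^Tk_\delta(\la_i-\la_j)\big(|q_i|^2+|q_j|^2\big)\,\dd t\\
&\le\frac C{N^2}V^\delta(S,S^c)+\frac12\int\!\!\int_{t_0}^T|F_t(\phi_{\delta,z})|^2\,\dd t\,\dd^2z\,.
\end{align*}
On $\CG$ only $|z|\le K+1$ contributes, and the corresponding functions $\phi_{\delta,z}$ form a compact family in the uniform norm. The last term is therefore $o_\BP(1)$ by Lemma \ref{L:mean}. Using \eqref{eq:norms} and \eqref{eq:hyp},
\begin{equation}\label{eq:Xi}
\Xi_\delta\le C\nf{W-V^\delta}+o_\BP(1)\,.
\end{equation}

To pass to the limit, divide $[t_0,T]$ into intervals $\Lambda$ of length $h$. For two measures $\theta,\theta'$ set
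\[
[\theta,\theta']=\frac1h\sum_\Lambda\iint_{(\Lambda\times\C)^2}k_\delta(z-z')\,\dd\theta(t,z)\,\dd\theta'(t',z')\,,
\]
and let $\Xi_{\delta,h}=[\nu_S,\mu_{S^c}]+[\nu_{S^c},\mu_S]$. Since $k_\delta$ is Lipschitz,
\[
|\Xi_{\delta,h}-\Xi_\delta|\le C_\delta\sum_\Lambda\nu(\Lambda\times\C)\cdot\frac1N\sum_j\sup_{t,t'\in\Lambda}|\la_j(t)-\la_j(t')|\,.
\]
By Lemma \ref{L:mean}, $\nu(\Lambda\times\C)$ converges in $L^1$ to a number which is at most $Ch$. By Doob's inequality, the second factor has mean at most $C(\E\nu(\Lambda\times\C))^{1/2}$. Hence the right-hand side tends to zero in probability as $N\to\infty$ and then $h\to0$.

For fixed $\delta$ and $h$, the variable $\Xi_{\delta,h}$ converges in law to $[p'm,(1-p)\rho]+[(1-p')m,p\rho]$. All the densities are bounded, so as $h\to0$ and then $\delta\to0$ this tends almost surely to
\[
\int_\CD\big(p'(1-p)+p(1-p')\big)\rho\,m\,.
\]
By \eqref{eq:Xi} and Proposition \ref{P:compact}, this integral vanishes almost surely. The claim follows.
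\end{proof}

Next we derive an equation for $p$. Put $t_1=3T/4$ and $\CD_1=\CD\cap\{t>t_1\}$.

\begin{claim}\label{clm:pde}
Almost surely, $\partial_t(p\rho)=\partial\bar\partial(pm)$ on $\CD_1$ in the sense of distributions.
\end{claim}

\begin{proof}
Equip $\R^N$ with the inner product $(x,y)=N^{-1}\sum_ix_iy_i$ and the associated norm $\|x\|$. Fix a real $\varphi\in C_c^\infty(\CD_1)$. By It\^o's formula,
\[
\mu_S(\partial_t\varphi)+\nu_S(\partial\bar\partial\varphi)=-(\ind_S,Z)\,,\qquad Z_i=2\re\int_{t_1}^T\partial\varphi(t,\la_i)\,\dd\la_i\,.
\]
Since countably many $\varphi$ suffice, it is enough to show that $(\ind_S,Z)=o_\BP(1)$ along a subsequence. The difficulty is that $S$ is not adapted.

The quadratic variation of $Z$ is the nonnegative operator $\Sigma$ given by
\[
(x,\Sigma x)=2\int_{t_1}^T\Big|\frac1N\sum_ix_i\,\partial\varphi(t,\la_i)\,q_i\Big|^2\dd t\,,
\]
and $\E\Tr\Sigma=\E\|Z\|^2\le C$. Let $g_1,g_2,\dots$ be real bounded continuous functions which are dense in the continuous functions on $[t_0,T]\times\{|z|\le K\}$. Writing $\ind_S(i)=g_l(t,\la_i)+(\ind_S(i)-g_l(t,\la_i))$, we get for every $l$
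\[
(\ind_S,\Sigma\ind_S)\le4\int|F_t(g_l\partial\varphi)|^2\dd t+C\nu_S\big((1-g_l)^2\big)+C\nu_{S^c}\big(g_l^2\big)\,.
\]
By Lemma \ref{L:mean} and Claim \ref{clm:seg}, the minimum of the right-hand side over $l\le k$ converges in law to $C\min_{l\le k}\int(p-g_l)^2m$. This tends to zero almost surely as $k\to\infty$, so
\begin{equation}\label{eq:QV}
(\ind_S,\Sigma\ind_S)=o_\BP(1)\,.
\end{equation}

Let $P_k$ be the orthogonal projection onto the span of the vectors $\big(\int_{t_0}^{t_1}g_l(t,\la_i(t))\dd t\big)_{i\in[N]}$, $l\le k$. It is determined by the path up to time $t_1$. Put $f_k=P_k\ind_S$. By Jensen's inequality,
\[
\|\ind_S-f_k\|^2\le C\min_{l\le k}\Big\{\mu_S\big((1-g_l)^2\big)+\mu_{S^c}\big(g_l^2\big)\Big\}\,.
\]
We argue as above, and then use \eqref{eq:QV} and $\Tr\Sigma=O_\BP(1)$. This gives
\begin{equation}\label{eq:fk}
\|\ind_S-f_k\|\to0\quad\text{and}\quad(f_k,\Sigma f_k)\to0
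\end{equation}
in probability, as $N\to\infty$ and then $k\to\infty$.

We now use a self-normalized martingale bound, of the kind introduced by Lai and Wei \cite{LW}. For $\kappa>0$ let $\Sigma_k=P_k\Sigma P_k$ and $R=(P_kZ,(\kappa+\Sigma_k)^{-1}P_kZ)$. View these quantities as processes in the upper limit of integration. By It\^o's formula, the finite variation part of $\dd R$ is at most $\Tr((\kappa+\Sigma_k)^{-1}\dd\Sigma_k)=\dd\log\det(1+\Sigma_k/\kappa)$. Fischer's determinant inequality then gives, for $j\le k$,
\[
\E R\le\E\log\det(1+\Sigma_k/\kappa)\le j\log(1+C/\kappa)+\kappa^{-1}\E\Tr\big((P_k-P_j)\Sigma\big)\,.
\]
Pass to a subsequence along which $e_k=\lim_N\E\Tr(P_k\Sigma)$ exists for all $k$. These numbers increase to a finite limit $e_\infty$, and
\[
\limsup_{N\to\infty}\kappa\,\E R\le\kappa j\log(1+C/\kappa)+e_\infty-e_j\,,\qquad\forall k\ge j\,.
\]
The right-hand side is made arbitrarily small by choosing first $j$ and then $\kappa$. On the other hand, $\|f_k\|\le1$, so the Cauchy--Schwarz inequality gives the pathwise bound
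\[
|(\ind_S,Z)|\le\|\ind_S-f_k\|\,\|Z\|+R^{1/2}\big(\kappa+(f_k,\Sigma f_k)\big)^{1/2}\,.
\]
Choosing $k$ last and using \eqref{eq:fk}, we conclude that $(\ind_S,Z)=o_\BP(1)$.
\end{proof}

By Claim \ref{clm:pde}, the bounded function $u=pm$ solves $\partial_t((\rho/m)u)=\partial\bar\partial u$ on $\CD_1$. This is a parabolic equation with a smooth positive coefficient, so it is hypoelliptic \cite{H}. Thus $p$ agrees almost everywhere on $\CD_1$ with a smooth function, which by Claim \ref{clm:seg} takes only the values $0$ and $1$. The open sets $\Omega_t$ increase to the connected set $\Omega_T$ as $t\uparrow T$, so $\CD_1$ is connected and $p$ is constant on it. Finally, the limit of $|S|/N$ equals $(T-t_1)^{-1}\int_{\CD_1}p\rho$, which is therefore $0$ or $1$. This contradicts the choice of $S$. \qed

\section{The matrix $\CK$ and the cycles of $\si$}\label{sec:5}

We keep the normalized inner product on $\R^N$, and write $\bar x=(x,1)$. Let $\BP'$ and $\E'$ refer to the choice of the switched collision and of $(I,J)$, given the path and all the bridges. Define the symmetric matrix $\CK_{ij}=N\,\BP'(I=i,J=j)$, so that
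\[
\E'[x(I)y(J)]=(x,\CK y)\,,\qquad(1,\CK1)=1\,.
\]
When $\Wa\ne0$ we have $\CK=N\Wa/\Wa([N],[N])$. The entries of $\Wa$ lie between $0$ and those of $W$, so $\nf{\Wa}\le\nf W$. By Propositions \ref{P:compact} and \ref{P:connected}, both $N^{-2}\Wa([N],[N])$ and its reciprocal are tight. We conclude that
\begin{equation}\label{eq:K1}
\|\CK\|^4\le\Tr\CK^4=O_\BP(1)\,,
\end{equation}
and that for every $\gamma\in(0,1/2)$,
\begin{equation}\label{eq:K2}
\Big(\min_{\gamma N\le|S|\le(1-\gamma)N}\BP'(I\in S,\,J\notin S)\Big)^{-1}=O_\BP(1)\,.
\end{equation}
From now on we use only these two properties and Proposition \ref{P:switch}. Note that $\CK$ and $\si$ are not independent.

\subsection{Short cycles}

\begin{lemma}\label{L:short}
Let $1\le n=o(N)$. With probability tending to one, $J\notin\{\si^sI:|s|\le n\}$ and the cycles of $I$ and $J$ are longer than $n$. Furthermore, the fraction of labels in cycles of length at most $n$ is $o_\BP(1)$.
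\end{lemma}

\begin{proof}
Let $\mathcal B$ be the event that $J=\si^sI$ for some $|s|\le n$. Cut each cycle of length at least $n$ into consecutive blocks with lengths in $[n,2n)$, and let each shorter cycle be a block. Let $\pi$ send each block to the next one along its cycle. The vectors $e_b=\ind_b/\|\ind_b\|$ are orthonormal, so $\sum_b(e_b,\CK e_{\pi^sb})^4\le\Tr\CK^4$ for every $s$. By H\"older's inequality,
\[
\BP'(\mathcal B)\le\sum_{s=-1}^1\sum_b\frac{\sqrt{|b|\,|\pi^sb|}}N\,(e_b,\CK e_{\pi^sb})\le3\Big(\frac{2n}N\Tr\CK^4\Big)^{1/4}\,.
\]
Hence $\BP(\mathcal B)\to0$.

Call a cycle short if its length is at most $n$, and let $S$ be the union of the short cycles. Multiplication by $(I\,J)$ increases the number of short cycles by at most $2$. Outside $\mathcal B$ it does not increase this number, and if also $I\in S$ it decreases it. By Proposition \ref{P:switch} the expected change is zero. Therefore $\BP(I\in S)\le3\BP(\mathcal B)\to0$, and the same holds for $J$.

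By \eqref{eq:K2}, the distance of $|S|/N$ from $\{0,1\}$ is now $o_\BP(1)$. Values near $1$ are excluded by the bound $\BP'(I\notin S)\le\|\CK\|(1-|S|/N)^{1/2}$.
\end{proof}

\subsection{Averaging along cycles}

For $n\ge1$, define the forward average along the cycles and its adjoint, the backward average, by
\[
\Pi x(i)=\frac1n\sum_{s=1}^nx(\si^si)\,,\qquad\Pi^*x(i)=\frac1n\sum_{s=1}^nx(\si^{-s}i)\,.
\]

\begin{lemma}\label{L:equi}
There is a deterministic choice of $n\in[N^{2/3},N^{3/4}]$ for which
\[
\sup_{x\in[-1,1]^N}\|\CK\,\Pi^*(x-\bar x)\|=o_\BP(1)\,.
\]
\end{lemma}

The idea is that, at a suitable scale, a cycle looks the same ahead of a typical label as behind it. The switching attaches what lies ahead of $J$ to what lies behind $I$. Since it preserves the measure, the cycles must look the same near $I$ and near $J$, and hence by \eqref{eq:K2} almost everywhere.

\begin{proof}
Let $\Phi(i)\in\R^N$ be $N$ times the $i$-th row of $\CK^2$. Then $(\Phi(i),y)=(\CK^2y)(i)$ and $N^{-1}\sum_i\|\Phi(i)\|^2=\Tr\CK^4$. Put $d(i)=\|\Pi\Phi(i)-\Pi^*\Phi(i)\|$.

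Composition with $\si$ is a unitary operator. On its eigenspace with eigenvalue $e^{\mathrm i\vartheta}$, $|\vartheta|\le\pi$, the operator $\Pi-\Pi^*$ has norm at most $C\min\{n|\vartheta|,(n|\vartheta|)^{-1}\}$. The sum of $\|d\|^2$ over all powers of two $n$ is therefore at most $C\Tr\CK^4$. So there is a power of two $n\in[N^{2/3},N^{3/4}]$ with $\E[\|d\|^2/\Tr\CK^4]\le C/\log N$, and we fix it. Since $\E'd(I)\le\|\CK\|\,\|d\|$, we obtain
\begin{equation}\label{eq:same}
\|\Pi\Phi(I)-\Pi^*\Phi(I)\|=o_\BP(1)\,.
\end{equation}
By Proposition \ref{P:switch}, the same estimate holds after the switching. By Lemma \ref{L:short}, with probability tending to one we have $\widetilde\si^sI=\si^sJ$ and $\widetilde\si^{-s}I=\si^{-s}I$ for $1\le s\le n$. Consequently,
\begin{equation}\label{eq:cross}
\|\Pi\widetilde\Phi(J)-\Pi^*\widetilde\Phi(I)\|=o_\BP(1)\,.
\end{equation}

Let us compare $\widetilde\Phi$ with $\Phi$. Set $r(i)=(\CK^2)_{ii}$. Then $\|r\|^2\le N^{-1}\Tr\CK^4$, so $r(I)$ and $r(J)$ are $O_\BP(N^{-1/2})$. Proposition \ref{P:switch} gives $|\CK-\widetilde\CK|^2\le4(r(I)+r(J))$, and hence
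\[
\frac1N\sum_i\|\Phi(i)-\widetilde\Phi(i)\|^2=|\CK^2-\widetilde\CK^2|^2\le\big(\|\CK\|+\|\widetilde\CK\|\big)^2|\CK-\widetilde\CK|^2=O_\BP(N^{-1/2})\,.
\]
The average of $\|\Phi-\widetilde\Phi\|$ over any $n$ distinct labels is thus $O_\BP((N/n)^{1/2}N^{-1/4})=o_\BP(1)$. We may therefore remove the tildes in \eqref{eq:cross}. Together with \eqref{eq:same}, this gives
\[
\Theta:=\|\Pi\Phi(I)-\Pi\Phi(J)\|=o_\BP(1)\,.
\]

For $\|y\|\le1$, let $v=\Pi\CK^2y$ and let $v_0$ be a median of its coordinates. Then $|v(I)-v(J)|\le\Theta$. Fix $\gamma\in(0,1/2)$. If more than $\gamma N$ coordinates exceed $v_0+\gamma$, then for each $s\in[v_0,v_0+\gamma]$ the set $\{v>s\}$ has between $\gamma N$ and $N/2$ elements. On the other hand,
\[
\int_{v_0}^{v_0+\gamma}\BP'\big(v(I)>s\ge v(J)\big)\,\dd s\le\E'\min\{\Theta,1\}=o_\BP(1)\,.
\]
By \eqref{eq:K2}, with probability tending to one this happens for no $y$. The same argument applies to the coordinates below $v_0-\gamma$. Since $\|v-v_0\|\le C\|\CK\|^2$, we get, simultaneously for all $\|y\|\le1$ and $x\in[-1,1]^N$,
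\[
\big|(\CK^2\Pi^*(x-\bar x),y)\big|=|(x-\bar x,v-v_0)|\le\frac2N\sum_i|v(i)-v_0|\le2\gamma+C\sqrt\gamma\,\|\CK\|^2\,.
\]
As $\gamma$ is arbitrary, this proves the lemma with $\CK^2$ in place of $\CK$. It remains to use $\|\CK u\|^2\le\|u\|\,\|\CK^2u\|$.
\end{proof}

\subsection{Proof of the main results}

The split-merge chain on $\CP$ samples two parts independently, with probabilities equal to their sizes. It merges them if they differ, and otherwise splits the sampled part uniformly. Let $\CT$ be its transition operator. The theorem of \cite{DMZZ} states that $\PD$ is the only invariant probability measure of this chain on $\CP$.

\begin{proof}[Proof of Theorem \ref{T:1}]
Let $\overline\CP$ be the set of nonincreasing nonnegative sequences with sum at most $1$. It is compact in the supremum norm, which induces the $\ell^1$ topology on $\CP$. Fix a continuous function $G$ on $\overline\CP$.

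Take $n$ from Lemma \ref{L:equi}. Let $I'=\si^{-s}I$ and $J'=\si^{-s'}J$, where $s,s'$ are independent and uniform in $[n]$, and include them in $\E'$. By Lemma \ref{L:equi}, uniformly over $x,y\in[-1,1]^N$,
\begin{equation}\label{eq:unif}
\E'[x(I')y(J')]=(\Pi^*x,\CK\,\Pi^*y)=\bar x\,\bar y+o_\BP(1)\,.
\end{equation}
Moving $i$ or $j$ one step along its cycle changes $\ell(\si\circ(i\,j))$ by at most $1/N$ in the supremum norm. So we may replace $(I,J)$ by $(I',J')$ in $G(\ell(\si\circ(I\,J)))$ at a cost $o(1)$.

Fix $\gamma>0$. Cut the cycles of length at least $\gamma N$ into consecutive blocks with lengths between $\gamma N$ and $3\gamma N$, and put all the remaining labels in one block. There are at most $1+1/\gamma$ blocks. When $i$ and $j$ each range over a block, $\ell(\si\circ(i\,j))$ varies by at most $C\gamma$. Apply \eqref{eq:unif} to the indicators of the blocks and let $\gamma\to0$. We find
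\begin{equation}\label{eq:T}
\E'G\big(\ell(\si\circ(I\,J))\big)=\frac1{N^2}\sum_{i,j}G\big(\ell(\si\circ(i\,j))\big)+o_\BP(1)=\CT G(\ell(\si))+o_\BP(1)\,.
\end{equation}

Let $E_N$ be events determined by $M(T)$, with probabilities bounded below along some subsequence. They are invariant under the switching, so Proposition \ref{P:switch} and \eqref{eq:T} give
\[
\E\big[G(\ell(\si))-\CT G(\ell(\si))\,\big|\,E_N\big]\longrightarrow0\,.
\]
Lemma \ref{L:short} holds for every sequence $n=o(N)$. Hence the expected fraction of labels in cycles shorter than $\gamma N$ tends to zero as $N\to\infty$ and then $\gamma\to0$. Every limit point of the conditional laws of $\ell(\si)$ is therefore carried by $\CP$. Since $\CT G$ is bounded and continuous on $\CP$, every limit point is invariant for the split-merge chain, and so equals $\PD$.

The conditional statement follows by taking for $E_N$ the event that the conditional expectation of a given test function exceeds its $\PD$ mean by a fixed amount, or falls short of it by that amount.
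\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
(1) The Ornstein--Uhlenbeck process can be written as $e^{-t/2}(A+B(e^t-1))$, with $A$ an independent Ginibre matrix. The scalar factor can be absorbed in the ordering. Almost surely the matrices $A$ are bounded and converge in $*$-moments to a circular element, for which $\Omega_t$ is the disc of radius $\sqrt{1+t}$. Apply Theorem \ref{T:1} conditionally on $A$.

(2) Every subsequence has a further subsequence converging to some $a$ with $T>4\|a\|^2$. The set $\Omega_T$ contains the disc $\{|z|<\sqrt T-\|a\|\}$, which contains the spectrum of $a$. So $\Omega_T$ is connected, by the remark following Theorem \ref{T:1}.

(3) The set $\CZ$ has real codimension two and $M(T)$ has a density, so almost surely the segment avoids $\CZ$. Continuation along the segment and along $\Gamma_N$ matches the eigenvalues of $M(T)$ with those of $A_N$. This is an ordering, and the associated permutation is the monodromy.
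\end{proof}

\appendix

\section{Proof of Lemmas \ref{L:det} and \ref{L:prob}}\label{app}

We start with a classical observation, see \cite{W}. Let $\la$ be an eigenvalue of $X\notin\CZ$, placed first in a Schur form, and let $X'$ be the complementary diagonal block. We reach $\CZ$ by moving a diagonal entry, or by making $X'-\la$ singular. Hence both $\gap(X)$ and the least singular value of $X'-\la$ are at least $\dist(X,\CZ)$. Solving for the left eigenvector, we obtain
\begin{equation}\label{eq:Wilk}
\gap(X)\ge\dist(X,\CZ)\,,\qquad\|Q_i\|\le1+\frac{\|X\|}{\dist(X,\CZ)}\,.
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:det}]
If $\dist(X,\CZ)\ge\eta^7$, then (1) and (2) follow from \eqref{eq:Wilk}, and (3) is vacuous. Otherwise, let $X_0$ be a nearest point of $\CZ$. Then $\dist(X_0,\CZ')\ge\eta/2$, and in a suitable orthonormal basis
\[
X_0=\begin{pmatrix}L&*\\0&X'\end{pmatrix}\,,\qquad L=\begin{pmatrix}\la&y\\0&\la\end{pmatrix}\,.
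\]
We reach $\CZ'$ by setting $y=0$, by making $X'-\la$ singular, or by giving $X'$ a repeated eigenvalue. Each of these operations therefore costs at least $\eta/2$. In particular $|y|\ge\eta/2$, and the distinct eigenvalues of $X_0$ are $\eta/2$-separated.

Surround these eigenvalues by open discs of radius $\eta/8$. For $z$ outside the discs, $\|(L-z)^{-1}\|\le C\eta^{-2}$, and $\|(X'-z)^{-1}\|\le CN\eta^{-2}$ by \eqref{eq:Wilk}. Thus $\|(X_0-z)^{-1}\|\le CN\eta^{-4}\le\eta^{-5}$. On the ball of radius $\eta^6$ around $X_0$, the resolvent is then bounded by $2\eta^{-5}$ outside the discs. The Riesz projections of the discs are consequently holomorphic on this ball, with norms at most $\eta^{-4}$. The projection $P$ of the disc around $\la$ has rank two, and the others have rank one. This proves (1).

On the range of $P$, the matrix $X$ has a $2\times2$ Schur form with bounded entries. Its resolvent in (2) is at most $CN^4$. Applying $f$ to it produces only values of $f$ and a bounded multiple of a divided difference. Summing over the discs proves (2).

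In case (3), $|X-X_0|\le\eps$ by \eqref{eq:Wilk}. The sum of the two eigenvalues is $\Tr(XP)$, and their squared difference is $D=2\Tr(X^2P)-(\Tr XP)^2$. Both are holomorphic on the ball, where $|D|\le1$. By Cauchy's estimates, the first two derivatives of $D$ are at most $C\eta^{-6}$ and $C\eta^{-12}$ on the ball of half the radius. Finally,
\begin{equation}\label{eq:dD}
\dd D(X_0)[E]=4\Tr\big((X_0-\la)PE\big)\,,
\end{equation}
so $|\nabla D(X_0)|\ge4|y|\ge2\eta$ and $|\nabla D(X)|\ge2\eta-C\eta^{-12}\eps\ge\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:prob}]
The set $\CZ$ is the zero set of the discriminant $\Delta(X)=\det(\Tr X^{j+k})_{0\le j,k<N}$, which has degree less than $N^2$. The rank of this Hankel matrix is the number of distinct eigenvalues. Together with \eqref{eq:dD}, this shows that $\CZ'=\{\Delta=0,\nabla\Delta=0\}$. By perturbing a Schur form we see that $\CZ'$ is nowhere dense in $\CZ$, so it has real codimension at least four.

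We use the tube estimate of Basu and Lerario \cite[Theorem 1.1]{BL}. Let $Z\subset\R^n$ have dimension at most $n-k$ and be defined by polynomials of degree at most $d$. If $x$ is uniform in a ball of radius $R$ and $r\le R/((4d+1)n)$, then
\[
\BP(\dist(x,Z)\le r)\le4e\,(4ndr/R)^k\,.
\]
For $t\in[t_0,T]$, the law of $M(t)$ is a mixture of uniform laws on balls centered at $A$, whose radii exceed $1$ except with probability $e^{-N}$. Hence, for $r\le N^{-5}$,
\[
\BP(\dist(M(t),\CZ)\le r)\le CN^8r^2+e^{-N}\,,\qquad\BP(\dist(M(t),\CZ')\le r)\le CN^{16}r^4+e^{-N}\,.
\]
The first bound and \eqref{eq:Wilk} give the assertion about the gaps. For regularity, take a time grid of mesh $N^{-22}$. Outside an event of probability $e^{-cN}$, the path moves by at most $\eta$ within each grid interval. A union bound with $r=2\eta$ costs $O(N^{-2})$.

It remains to show that $M(t)$ is spread. Let $s_1\le\dots\le s_N$ be the singular values of $M(t)-z$. We first follow an argument of Tao and Vu \cite{TV}. Fix $j\ge\log^2N$ and delete $\lfloor j/2\rfloor$ rows. Outside an event of probability $Ne^{-cj}$, each remaining row is at squared distance at least $cj/N$ from the span of the others. The sum of the inverse squares of these distances equals the sum of the inverse squares of the singular values of the smaller matrix. By interlacing, $(j/2)s_j^{-2}\le N^2/(cj)$. Taking a polynomially fine grid in $(t,z)$, we conclude that with probability tending to one,
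\[
s_j\ge cj/N\qquad\text{for all }j\ge\log^2N,\ t\in[t_0,T],\ |z|\le K+2\,.
\]

Assume this, and that $M(t)$ is regular. Suppose that a disc of radius $\delta\in[1/N,1]$ contains $k\ge\log^3N$ eigenvalues of $M(t)$. By comparing areas, the disc contains a point $z$ at distance at least $N^{-2}$ from the spectrum. At this point $s_1\ge N^{-C}$, by Lemma \ref{L:det}(2). Weyl's product inequality now gives
\[
(2\delta)^k\ge\prod_{j\le k}s_j\ge N^{-C\log^2N}\Big(\frac{ck}N\Big)^k\,,
\]
and so $k\le C\delta N$. Smaller radii follow by monotonicity, and larger ones are trivial.
\end{proof}

\end{document}
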